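\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hol}{hol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\h}{\mathfrak{h}}

\title[Slice pretzel knots are ribbon]{The slice-ribbon conjecture for pretzel knots without single twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a pretzel knot $P(p_1,\dots,p_n)$, with any number of strands and with all $|p_i|\geq 2$, is smoothly slice if and only if it is ribbon. This happens exactly when repeatedly deleting adjacent opposite parameters leaves one parameter, or two with sum $\pm1$, as conjectured by Lecuona and Bryant. The main difficulty is to obstruct the sliceness of mutants of ribbon knots. For odd pretzel knots we do this with an extension theorem for unitary representations over definite 4-orbifolds, and for even pretzel knots with a computation of Casson-Gordon signature functions.
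\end{abstract}

\maketitle

\section{Introduction}

Fox's Slice-Ribbon Conjecture predicts that a knot which bounds a smooth disc in $B^4$ also bounds a ribbon disc. After Lisca proved it for rational knots \cite{Lis07}, pretzel knots became the standard test case. We call $P(p_1,\dots,p_n)$ \emph{even} if one of the $p_i$ is even, and \emph{odd} otherwise. Unless we say otherwise, slice means smoothly slice and, as in \cite{GJ11,Lec15}, \emph{all parameters satisfy $|p_i|\geq 2$}.

When two cyclically adjacent parameters are opposite, a band move splits off an unknot and deletes them. Following \cite{Bry17}, we call a pretzel knot \emph{simple ribbon} if a sequence of such deletions leaves either one parameter or two parameters with sum $\pm 1$. What remains is then the unknot, so simple ribbon knots are ribbon \cite[Proposition 2.1]{Lec15}. Lecuona conjectured that there are no other ribbon pretzel knots \cite[Section 2]{Lec15}, and Bryant that there are no other slice ones \cite{Bry17}. The first case is due to Greene and Jabuka.

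\begin{thm}[\cite{GJ11}]
A slice odd 3-strand pretzel knot is simple ribbon.
\end{thm}

Miller \cite{Mil17} used Casson-Gordon signatures to extend this to topologically slice knots with nontrivial Alexander polynomial, and raised the question of what happens with more strands. There the known classifications hold only up to reordering the parameters.

\begin{thm}[\cite{Bry17}]
The parameters of a slice odd 5-strand pretzel knot can be reordered to give a simple ribbon knot.
\end{thm}

\begin{thm}[\cite{Lec15,KLS22,Sau26}]\label{lecuona}
The parameters of a slice even pretzel knot consist of pairs $q,-q$, together with either one further parameter or two further parameters with sum $\pm1$.
\end{thm}

Lecuona \cite[Theorem 1.1]{Lec15} proved Theorem~\ref{lecuona} outside an exceptional family. Kim, Lee and Song \cite{KLS22} reduced that family, and the recent preprint of Saurabh \cite[Corollary 1.3]{Sau26} eliminates it. Lecuona and Wand's classification of fibered ribbon pretzel knots \cite{LW26} is also up to reordering.

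The reason for this limitation is that reordering is a composition of mutations, and so does not change the double branched cover. Order does matter: Herald, Kirk and Livingston \cite{HKL10} showed with twisted Alexander polynomials that $P(3,5,-3,-5,7)$ is not slice, and Miller \cite{Mil15} did the same for infinitely many 4-strand mutants of ribbon knots. See also \cite{Long14}, and \cite{AKPR21} for 4-strand links. We treat every number of strands and every order.

\begin{thm}\label{oddthm}
Let $K$ be an odd pretzel knot with all $|p_i|\geq 2$. Then $K$ is slice iff $K$ is ribbon iff $K$ is simple ribbon.
\end{thm}

\begin{thm}\label{eventhm}
Let $K$ be an even pretzel knot with all $|p_i|\geq 2$. Then $K$ is slice iff $K$ is ribbon iff $K$ is simple ribbon.
\end{thm}

Together these prove the conjectures of Lecuona and Bryant. Theorem~\ref{oddthm} does not depend on the earlier classifications, while Theorem~\ref{eventhm} uses Theorem~\ref{lecuona}. One consequence is that sliceness is rare among the mutants of a ribbon pretzel knot.

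\begin{cor}
Let $q_1,\dots,q_k\geq 3$ be distinct odd integers, and let $|r|\geq 2$ be different from all of them. Among the $(2k)!$ orderings $(p_1,\dots,p_{2k})$ of $\pm q_1,\dots,\pm q_k$, the proportion for which $P(p_1,\dots,p_{2k},r)$ is slice is exactly $2^k/(k+1)!$.
\end{cor}

\begin{proof}
The knot is simple ribbon iff the matching of $q_i$ with $-q_i$ has no crossings. There are $\frac{(2k)!}{k!(k+1)!}$ noncrossing matchings, and each can be labeled in $2^kk!$ ways.
\end{proof}

We first show that a slice disc determines a pairing of opposite parameters, and then that no two pairs cross. In the odd case, two crossing pairs give a definite 4-orbifold with four cone points. A count of flat connections shows that its fundamental group has many $U(3)$ representations. On the other hand, the lift of $K$ is null-homotopic in this orbifold, and the resulting relation, which depends on the order of the parameters, forbids some of those representations. In the even case we use twisted signatures instead.

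Two questions remain open here. We do not classify the slice pretzel knots with parameters $\pm1$, where there are additional ribbon knots such as $P(1,q,-q-4)$. Our arguments also use smoothness, so they do not determine which pretzel knots are topologically slice.

\section{Flat connections on definite 4-manifolds}\label{gauge}

On a bundle that admits a flat connection, the Chern-Weil formula gives $\|F^+\|=\|F^-\|$ for the curvature $F$ of any connection. The flat connections are therefore the solutions of the Fredholm equation $F^+=0$, and they form a compact moduli space. We will count them mod 2. For the analytic background we refer to \cite{DK90}, to \cite{FS85} for orbifolds, and to \cite{Tau87,Don02} for cylindrical ends.

Let $\s$ be a smooth section of a Hilbert bundle over a separable Hilbert manifold $\mathcal B$. We say that $\s$ \emph{has index $d$} if its zero set is compact and its linearization at each zero is Fredholm of index $d$. Fredholm maps are locally proper, so on a neighborhood of the zero set a small generic finite rank perturbation of $\s$ vanishes on a closed $d$-manifold. When $d=0$, the parity of the number of points is the \emph{degree} $\deg\s\in\Z_2$. It is zero if $\s$ has no zeros, and it is constant in one-parameter families whose total zero set is compact.

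If an involution $g$ of the bundle commutes with $\s$, then $\s$ restricts to a section $\s^g$ of the invariant subbundle over the fixed set $\mathcal B^g$. The following is a standard form of Smith theory.

\begin{lem}\label{smith}
Suppose that $\s$ has index $d\geq0$ and $\s^g$ has index $0$. If $d=0$ then $\deg\s^g=\deg\s$, and if $d>0$ then $\deg\s^g=0$.
\end{lem}

\begin{proof}
Perturb $\s$ equivariantly so that $\s^g$ is transverse. At each of its finitely many zeros, the linearization of $\s$ on the $(-1)$-eigenspaces has index $d\geq 0$. We make it onto by adding a small finite rank linear map times an invariant cutoff function. The action is free away from $\mathcal B^g$, so a further equivariant perturbation makes $\s$ transverse everywhere. Its zero set is now a closed $d$-manifold with an involution whose fixed points are the zeros of $\s^g$. The case $d=0$ follows. If $d>0$, remove balls around the fixed points and take the quotient. The boundary is a union of copies of $\R P^{d-1}$, and evaluating $w_1^{d-1}$ of the double cover shows that their number is even.
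\end{proof}

For a closed oriented 3-manifold $M$ and $\alpha:\pi_1(M)\to U(r)$, let $\rho(M,\alpha)$ be the Atiyah-Patodi-Singer invariant \cite{APS75}. It changes sign with the orientation of $M$ and is unchanged by complex conjugation of $\alpha$. If $\alpha$ extends over a compact 4-manifold $X$ with $\partial X=M$, then
\begin{equation}\label{aps}
\rho(M,\alpha)=\sign_\alpha(X)-r\sign(X).
\end{equation}
We write $h^i$ for twisted Betti numbers, and $h^\pm$ for the positive and negative indices of the twisted intersection form.

\subsection{Extending representations}

The next theorem is modeled on Gerstenhaber and Rothaus' use of degrees to solve equations in $U(r)$ \cite{GR62}. For other results on extending representations over definite 4-manifolds, see \cite{ADHLP}.

\begin{thm}\label{extension}
Let $Z$ be a closed connected oriented 4-orbifold with $b_1=b^+=0$ and orbifold fundamental group $G$. Suppose that $Z$ has exactly four singular points, whose links are lens spaces $L_1$, $L_2$, $L_3=-L_1$ and $L_4=-L_2$, with $|\pi_1(L_1)|=p$ and $|\pi_1(L_2)|=q$. Choose generators of the groups $\pi_1(L_i)$ that agree up to inversion under these identifications, and let $y_1,\dots,y_4\in G$ be any conjugates of their images. Suppose that
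\begin{enumerate}
\item $G^{ab}$ has odd order;
\item $[y_1]=-[y_3]$ and $[y_2]=-[y_4]$ generate a subgroup of $G^{ab}$ of order $pq$.
\end{enumerate}
Let $c\in G$ satisfy $c^2=1$. Then for all $A_1,A_2\in U(r)$ with $A_1^p=A_2^q=1$ there is a homomorphism $\alpha:G\to U(r)$ such that $\alpha(c)=1$ and, for $i=1,2$, $\alpha(y_i)=A_i$ and $\alpha(y_{i+2})$ is conjugate to $A_i^{-1}$.
\end{thm}

\begin{proof}
Let $\mathcal C_i$ be the conjugacy class of $A_i$. Let $\mathcal R$ be the set of representations with $\alpha(c)=1$ and $\alpha(y_i),\alpha(y_{i+2})^{-1}\in\mathcal C_i$ for $i=1,2$. Since $c$ and the $y_i$ have finite order, $\mathcal R$ is open and closed in the compact space $\operatorname{Hom}(G,U(r))$. Its elements define finitely many isomorphism classes of orbifold bundles. Take the disjoint union, over these bundles, of the spaces of $L^2_3$ connections with a frame at a smooth base point, modulo gauge. This is a Hilbert manifold, on which $U(r)$ acts by changing the frame. Choose an invariant open subset $\mathcal B$ in which the zero set of $\s=F^+$ is exactly $\mathcal R$.

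For $i=1,2$, the element $y_i$ is given by a path from the base point to the $i$th singular point together with a generator of the local group. We may take the two paths to be embedded and to meet only at the base point. Parallel transport along them carries the actions of these generators back to the base point, and so defines an equivariant map
\[
\hol:\mathcal B\to\mathcal C_1\times\mathcal C_2
\]
which sends $\alpha\in\mathcal R$ to $(\alpha(y_1),\alpha(y_2))$. Varying the connection along the paths shows that $\hol$ is a submersion.

We now compute indices. Let $\alpha\in\mathcal R$ take values in $H=U(1)^k\times U(r-k)$ for some $0\leq k<r$, and let $\h$ be the Lie algebra of $H$, viewed as a flat bundle. Hypothesis (2), applied to the $k$ one-dimensional summands, shows that $\alpha(y_{i+2})$ is conjugate to $\alpha(y_i)^{-1}$ within $H$. So the $\rho$-invariants of $\h\otimes\C$ on $L_i$ and $L_{i+2}$ cancel. Let $Z_0$ be the complement of cone neighborhoods of the singular points, and let $\h^{y}$ denote the subspace fixed by $\alpha(y)$. By \eqref{aps}, the twisted signature of $Z$ is $\sign(Z_0)\dim\h$. Its twisted Euler characteristic is $\chi(Z_0)\dim\h+\sum_{i=1}^4\dim\h^{y_i}$. Since $\chi(Z_0)+\sign(Z_0)=-2$, half the sum of these two numbers is
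\[
h^0-h^1+h^+=\dim\h^{y_1}+\dim\h^{y_2}-\dim\h .
\]
The linearization of $\s$ on framed connections, with coefficients in $\h$, therefore has index
\begin{equation}\label{index}
\dim\h-(h^0-h^1+h^+)=\dim(\h/\h^{y_1})+\dim(\h/\h^{y_2}).
\end{equation}

For $k=0$ the right side is $\dim(\mathcal C_1\times\mathcal C_2)$. Thus the restriction of $\s$ to each fiber of $\hol$ has index $0$. Its degree does not depend on the fiber, since $\mathcal C_1\times\mathcal C_2$ is connected and $\mathcal R$ is compact. It suffices to show that this degree is $1$, and we compute it over a pair of diagonal matrices.

Let $g_j$ be the diagonal matrix with $j$th entry $-1$ and other diagonal entries $1$. These commuting involutions act on our fiber. A zero fixed by $g_1,\dots,g_k$ takes values in $H$, and the invariant part of the linearization there is the part with coefficients in $\h$. The right side of \eqref{index} is the dimension of the invariant part of the tangent space of $\mathcal C_1\times\mathcal C_2$. Hence the restriction of $\s$ to the fixed set of $g_1,\dots,g_k$ in the fiber has index $0$, for every $k$.

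Applying Lemma~\ref{smith} $r-1$ times, we reduce to diagonal connections. There all zeros are transverse, because $b_1=b^+=0$. By (1) and (2), every diagonal representation with the prescribed values on $y_1$ and $y_2$ lies in $\mathcal R$, and there are $(|G^{ab}|/pq)^r$ of them. This number is odd.
\end{proof}

\subsection{Signatures of slice disc exteriors}

For even pretzel knots we need the Casson-Gordon signature obstruction \cite{CG86} without the usual restriction to characters of prime power order. That gauge theory removes this restriction for smooth discs is an idea of Fintushel-Stern, Mati\'c and Ruberman \cite{FS87,Mat88,Rub88}. We include a proof of the version that we use.

\begin{prop}\label{vanishing}
Let $V$ be the exterior of a smooth slice disc, let $M=\partial V$, and let $V_2\to V$ be the connected double cover. Suppose that $\alpha:\pi_1(V)\to U(2)$ is induced from a character $\psi:\pi_1(V_2)\to U(1)$ and that $H_*(M;\alpha)=0$. Then $\rho(M,\alpha)=0$.
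\end{prop}

\begin{proof}
Let $M_2=\partial V_2$, so $H_*(M_2;\psi)=0$. Recall that $V_2$ is a $\Z_2$-homology circle and that $H_1(V_2,M_2)$ has odd order. By \eqref{aps}, $\rho(M,\alpha)=\sign_\psi(V_2)$. Suppose this is nonzero, and choose the orientation so that it equals $-d<0$.

Attach a cylindrical end to $V_2$. Consider the pairs of characters $(\psi_1,\psi_2)$ of $\pi_1(V_2)$ that restrict to $(\psi,1)$ on $M_2$. There are $|H_1(V_2,M_2)|^2$ of them, an odd number. Each gives a $U(2)$ bundle identified over the end with the flat bundle $\psi\oplus1$. For each isomorphism class of bundle with identification that arises, take the connections that differ from this flat connection by an exponentially decaying form, modulo gauge transformations that decay to the identity. Here decay is measured in Sobolev spaces with a small positive weight. Let $\mathcal B$ be the disjoint union of these connected Hilbert manifolds.

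The section $\s=F^+$ is Fredholm and its zeros are flat. A zero can be gauged to equal $\psi\oplus 1$ on the end. So the zero set is compact, being a union of components of the space of representations of $\pi_1(V_2)$ with this restriction to $\pi_1(M_2)$. The matrix $g=\diag(1,-1)$ acts by changing the identification on the end, and the fixed zeros are the pairs $(\psi_1,\psi_2)$. At such a pair the adjoint bundle is $\R^2\oplus\C_{\psi_1\bar\psi_2}$.

With trivial coefficients, the weighted complex $\Omega^0\to\Omega^1\to\Omega^+$ is acyclic. Indeed, a decaying form in the kernel of $d^+$ is closed by Stokes' theorem, and $H^1(V_2,M_2;\R)=0$. An element of the cokernel is a closed self-dual form asymptotic to a translation invariant harmonic form. It is exact since $H^2(V_2;\R)=0$, so its limit vanishes, and an exact $L^2$ harmonic form is zero \cite[I, Proposition 4.9]{APS75}. Hence $\s^g$ is transverse of index $0$, and $\deg\s^g=1$.

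The character $\psi_1\bar\psi_2$ is acyclic on $M_2$, so its complex has real index $2(h^1-h^+)$. We have $h^0=h^4=0$, $h^1=h^3$ and $\chi(V_2)=0$, which give $2h^1=h^++h^-$. The index is therefore $-\sign_{\psi_1\bar\psi_2}(V_2)$, and this equals $d$ by \eqref{aps}. Every component of $\mathcal B$ contains a fixed zero, so $\s$ has index $d>0$. This contradicts Lemma~\ref{smith}.
\end{proof}

\section{Double branched covers of slice pretzel knots}\label{covers}

For the rest of the paper $K=P(p_1,\dots,p_n)$ is slice. We assume that $n\geq3$, since otherwise $K$ is the unknot $P(p_1)$ or the torus knot $T(2,p_1+p_2)$, and our theorems are clear. Let $Y=\Sigma_2(K)$, and let $W$ be the double cover of $B^4$ branched over a fixed slice disc. It is a $\Z_2$-homology ball.

The Seifert space $Y$ is surgery on a $0$-framed unknot and $n$ of its meridians, with framings $p_1,\dots,p_n$. Let $\mu_0,\mu_1,\dots,\mu_n$ be the meridians of these components. Then $\mu_0$ is a regular fiber, and $\mu_1+\dots+\mu_n=0$ in $H_1(Y)$.

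Draw the twist regions of $K$ vertically, from left to right. The two arcs that join region $i$ to region $i+1$ form \emph{gap $i$}, with indices mod $n$. Sending the meridians of both arcs to $\tau_i$ defines a homomorphism from the knot group onto
\[
\Delta=\langle \tau_0,\dots,\tau_{n-1}\mid \tau_i^2=(\tau_{i-1}\tau_i)^{p_i}=1\rangle .
\]
It identifies $\pi_1(Y)/\langle\mu_0\rangle$ with the subgroup $\Delta^+$ of words of even length, and $\mu_i$ with $\tau_{i-1}\tau_i$ \cite[Chapter 12]{BZ}.

\begin{prop}\label{pairing}
There is a collection of disjoint pairs $\{i,j\}\subset\{1,\dots,n\}$ with $p_i=-p_j$ which has the following properties.
\begin{enumerate}
\item Either one index is unpaired, or two are and their parameters sum to $\pm1$.
\item The image of $H_1(Y)$ in $H_1(W)/\langle\mu_0\rangle$ is the direct sum of a subgroup containing the unpaired $\mu_k$ and, for each pair $\{i,j\}$, a cyclic group of order $|p_i|$ generated by $\mu_i=-\mu_j$.
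\end{enumerate}
\end{prop}

Note that paired parameters are odd, since $K$ has at most one even parameter. We prove the proposition by determining a lattice embedding, in the manner of \cite{Lis07,GJ11,Lec15}.

\subsection{The embedding}

After reflecting $K$ we may assume that $\epsilon=\sum 1/p_i>0$. Let $a_1,\dots,a_m$ be the positive parameters and $-b_1,\dots,-b_l$ the negative ones. Then $Y$ bounds a negative definite star-shaped plumbing $X$ \cite[Section 3]{Lec15}. The central vertex $v_0$ has weight $-m$. Each $a_i$ gives a leg which is a chain of $a_i-1$ vertices of weight $-2$, and each $b_j$ gives a leg with a single vertex $w_j$ of weight $-b_j$.

By Donaldson's theorem \cite{Don87}, the intersection form of $\widehat X=X\cup -W$ is diagonal. Changing its sign, we regard $\Lambda=H_2(X)$ as a sublattice of the Euclidean lattice $\Z^N$, where $N=\sum a_i+l+1-m$. Its index is odd, so the vertices are linearly independent mod 2.

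A chain vertex has the form $\pm f\pm f'$ for standard basis vectors $f,f'$, and we view it as an edge joining $f$ to $f'$. Independence mod 2 shows that these edges form a forest. Two edges then meet exactly when the vertices are adjacent in a chain, so the chains give disjoint paths. After changes of sign, the $i$th chain is
\[
f_{i,1}-f_{i,2},\ \dots,\ f_{i,a_i-1}-f_{i,a_i}.
\]
We call $f_{i,1},\dots,f_{i,a_i}$ the $i$th \emph{block}, and write $F_i$ for its sum. The vector $v_0$ has a nonzero coordinate in each block and has square $m$. So we can arrange that $v_0=\sum_i f_{i,1}$. Each $w_j$ is orthogonal to the chains, and with the appropriate sign we have
\[
w_j=\sum_i c_{ji}F_i+w_j',\qquad \sum_i c_{ji}=1,\qquad b_j=\sum_i a_ic_{ji}^2+|w_j'|^2,
\]
where $w_j'$ lies in the span of the $l+1-m$ basis vectors outside the blocks.

\begin{lem}\label{oddlattice}
If $K$ is odd, then $l=m-1$ and, after renumbering, $w_j=F_j$ for all $j$.
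\end{lem}

\begin{proof}
The signature of $K$ is $\pm(m-l-1)$ \cite[Theorem 1]{Bry17}. Hence $l=m-1$ and all $w'_j$ vanish. The vectors $c_j=(c_{j1},\dots,c_{jm})$ are orthogonal for the inner product $\langle x,y\rangle=\sum a_ix_iy_i$ on $\R^m$, and $\langle c_j,c_j\rangle=b_j$. Let $L\subset\Z^m$ be the lattice they span. Let $\kappa$ be a unit vector orthogonal to $L$, with $S=\sum\kappa_i\geq0$. Since $\kappa$ and the $c_j/\sqrt{b_j}$ form an orthonormal basis, we have $\kappa_i\kappa_{i'}+\sum_jc_{ji}c_{ji'}/b_j=0$ for $i'\neq i$. Summing over $i'\neq i$ gives
\begin{equation}\label{kappa}
\kappa_i(S-\kappa_i)=\sum_j\frac{c_{ji}(c_{ji}-1)}{b_j}\geq0 .
\end{equation}
So $\kappa_i\geq0$ for all $i$. Let $k$ be the primitive integer vector that is a positive multiple of $(a_1\kappa_1,\dots,a_m\kappa_m)$. Its entries are nonnegative, and its ordinary dot product with $L$ is zero. We will show that only one entry is nonzero.

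We use Greene and Jabuka's observation \cite{GJ11} that every coset of $\Lambda$ meets $\{0,1\}^N$. To recall the reason, a characteristic vector $\xi\in\Z^N$ comes from a spin$^c$ structure on $\widehat X$. Its restriction to $Y$ extends over $W$, and so has correction term zero. The plumbing has at most one bad vertex, so by \cite[Corollary 1.5]{OS03} the least square of a vector in $\xi+2\Lambda$ is $N$. Such a vector has all entries $\pm1$, and the observation follows.

The surjection $\Z^N\to\Z^m$ given by $x\mapsto(x\cdot F_i)_i$ kills the chains. It sends $v_0$ to $(1,\dots,1)$, $w_j$ to $(a_ic_{ji})_i$, and $\{0,1\}^N$ into $\prod[0,a_i]$. Given $\gamma,d\in\Z^m$, apply the observation to a preimage of $(d_i-a_i\gamma_i)_i$. We obtain $t\in\Z$ and $\eta\in\gamma+L$ with
\begin{equation}\label{box}
a_i\eta_i\leq d_i+t\leq a_i(\eta_i+1)\quad\text{for all }i.
\end{equation}
Note that $k\cdot\eta=k\cdot\gamma$, and that all $a_i\geq 3$.

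First take $d=(0,1,\dots,1)$ and any $\gamma$ with $k\cdot\gamma=-1$. By \eqref{box}, either all $\eta_i\geq0$, or else $\eta_1\leq-1$ and all $\eta_i\leq0$. Since $k\cdot\eta=-1$, we get $k_1\leq1$. By symmetry, all $k_i\in\{0,1\}$.

Now suppose that two entries are nonzero, say $k_1=k_2=1$. Take $d=(0,a_2-1,1,\dots,1)$ and $\gamma=(1,-1,0,\dots,0)$, so that $k\cdot\eta=0$. By \eqref{box}, $t\leq-1$ would give $k\cdot\eta<0$, and $t\geq2$ would give $k\cdot\eta>0$. If $t=0$ then only $\eta_1$ can be nonzero, and if $t=1$ then only $\eta_2$ can be. Hence $\eta=0$, and $\gamma=\sum n_jc_j$ for some integers $n_j$. Taking squares,
\[
a_1+a_2=\sum_i a_i\sum_j(n_jc_{ji})^2 .
\]
The inner sums for $i=1$ and $i=2$ are at least $1$. So exactly two of the products $n_jc_{ji}$ are nonzero, one with $i=1$ and one with $i=2$. Taking coordinate sums gives $\sum n_j=0$, so at least two $n_j$ are nonzero. It follows that some $c_j$ is supported in the first coordinate, which contradicts $k\cdot c_j=0$.

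Thus $\kappa$ has one nonzero entry, and the left side of \eqref{kappa} vanishes for every $i$. Therefore all $c_{ji}\in\{0,1\}$, and the $c_j$ are distinct standard basis vectors.
\end{proof}

\begin{lem}\label{evenlattice}
Suppose that $K$ is even. If $n$ is odd, then the conclusion of Lemma~\ref{oddlattice} holds. If $n$ is even, then $l=m$ and, after renumbering, $w_j=F_j$ for $j<m$ and $w_m=F_m+w_m'$ with $|w_m'|=1$.
\end{lem}

\begin{proof}
The orthogonal complement of the legs is a line, and the projection of $v_0$ to it has square $m-\sum\frac{a_i-1}{a_i}-\sum\frac1{b_j}=\epsilon$. If the $i$th column of $(c_{ji})$ is zero, then $F_i$ spans this line, and so $\epsilon=1/a_i$. In particular at most one column is zero. We compare Theorem~\ref{lecuona} with the identity
\[
\sum_j b_j=\sum_i a_i\sum_jc_{ji}^2+\sum_j|w_j'|^2 .
\]

If $n$ is odd, then $l=m-1$, $\epsilon=1/a$ for some parameter $a>0$, and $\sum b_j=\sum a_i-a$. So some column is zero, and it has $a_i=a$. Each other column then has exactly one nonzero entry.

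If $n$ is even, then $l=m$, $\epsilon=1/(a(a+1))$ for some parameters $a>0$ and $-a-1$, and $\sum b_j=\sum a_i+1$. A zero column would give a second even parameter $a(a+1)$, so there is none. As all $a_i\geq2$, each column has exactly one nonzero entry, and $\sum|w_j'|^2=1$.

In both cases the lemma follows, because each row has sum $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pairing}]
Pair the parameters $a_j$ and $-b_j$ whenever $w_j=F_j$. The two lemmas give (1).

For (2) we use the exact sequence $H_2(\widehat X)\to H_2(\widehat X,W)\to H_1(W)$. It presents the image of $H_1(Y)$ in $H_1(W)$ by the meridians $m_v$ of the spheres $v$, with one relation $\sum_v(f\cdot v)m_v=0$ for each basis vector $f$. Set $m_{v_0}=\pm\mu_0$ equal to zero. The two legs of a pair involve only one block, and no other leg involves that block, so each pair gives a direct summand. Writing $a=a_j$ and $w=w_j$, its relations are
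\[
m_w+m_1=0,\qquad m_w-m_{k-1}+m_k=0\quad(1<k<a),\qquad m_w-m_{a-1}=0 .
\]
This is a cyclic group of order $a$ generated by $m_w$. Each $\mu_i$ is a combination of the meridians of its own leg, and $m_w$ is up to sign the $\mu_i$ of the negative parameter. Projecting the relation $\mu_1+\dots+\mu_n=0$ to the summand finishes the proof.
\end{proof}

From now on, a \emph{pair} is one of those given by Proposition~\ref{pairing}. Two pairs \emph{cross} if they are $\{i_1,i_3\}$ and $\{i_2,i_4\}$ with $i_1<i_2<i_3<i_4$.

\section{Sliceness of odd pretzel knots}

\begin{proof}[Proof of Theorem~\ref{oddthm}]
We must show that our slice knot $K$ is simple ribbon. Since $n$ is odd there is one unpaired index, and after a cyclic permutation it is $n$. By Proposition~\ref{oddcross} below, no two pairs cross. So an innermost pair is adjacent. We delete it and repeat, until only $p_n$ is left.
\end{proof}

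The order of the parameters enters through the following description of the longitude.

\begin{lem}\label{longitude}
Let $K$ be odd. There are $y_1,\dots,y_n\in\Delta^+$, with $y_i$ conjugate in $\Delta^+$ to the generator $\mu_i^{-(p_i+1)/2}$ of $\langle\mu_i\rangle$, such that
\[
c:=y_1y_2\cdots y_n=y_1^{-1}y_2^{-1}\cdots y_n^{-1}
\]
and the longitude of $K$ maps to $c^{\pm2}$.
\end{lem}

\begin{proof}
Let $g_i=(\tau_i\tau_{i-1})^{(p_i+1)/2}$. Since $p_i$ is odd, the only elements of the dihedral group $\langle\tau_{i-1},\tau_i\rangle$ that conjugate $\tau_{i-1}$ to $\tau_i$ are $g_i$ and $g_i\tau_{i-1}$. Put $c_i=g_i\cdots g_1$, with $c_0=1$, and $y_i=c_{i-1}^{-1}g_ic_{i-1}$. Then $c=c_n$ and $c_i\tau_0c_i^{-1}=\tau_i$. Conjugation by $\tau_{i-1}$ inverts $g_i$, so conjugation by $\tau_0$ inverts $y_i$. As $\tau_0=\tau_n$ commutes with $c$, we get the two expressions for $c$.

Up to inversion and a power of the meridian, the longitude is the product of the Wirtinger generators that one passes under while traveling along $K$. An odd twist region joins its left ends to its right ends, so $K$ runs twice through regions $1,\dots,n$ in order. A passage through region $i$ contributes an element of $\langle\tau_{i-1},\tau_i\rangle$ that conjugates $\tau_{i-1}$ to $\tau_i$. Using $\tau_ig_i=g_i\tau_{i-1}$ to move reflections to the right, we find that the image of the longitude or its inverse is $c^2$ or $c^2\tau_0$. It lies in $\Delta^+$, so it is $c^2$.
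\end{proof}

\begin{lem}\label{matrices}
Let $\zeta\neq\pm1$ be a unit complex number, let $u=(1,1,1)/\sqrt3$, and let $A_1=1+(\zeta-1)uu^*\in U(3)$. Let $A_2\in U(3)$ be diagonal with distinct eigenvalues. Then no $A_3\in U(3)$ conjugate to $A_1^{-1}$ satisfies $A_1A_2A_3=A_3A_2A_1$.
\end{lem}

\begin{proof}
Suppose otherwise, and write $A_3^{-1}=1+(\zeta-1)vv^*$ for a unit vector $v$. The relation says that $A_1A_2$ commutes with $A_3A_2$, and hence with $A_1A_3^{-1}$. A vector $x$ is fixed by $A_1A_3^{-1}$ iff $(\zeta-1)vv^*x=(\bar\zeta-1)uu^*x$. Whether or not $u$ and $v$ are proportional, this holds iff $x\in U=\{u,v\}^\perp$. So $U$ is preserved by $A_1A_2$. It is fixed pointwise by $A_1$, and is therefore preserved by $A_2$. Since $U\neq0$, it contains a coordinate vector. But no coordinate vector is orthogonal to $u$.
\end{proof}

\begin{prop}\label{oddcross}
If $K$ is odd, then no two pairs cross.
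\end{prop}

\begin{proof}
Suppose that $\{i_1,i_3\}$ and $\{i_2,i_4\}$ cross, and let $p=|p_{i_1}|$ and $q=|p_{i_2}|$. Form an orbifold $Z$ from $\widehat X$ by replacing a regular neighborhood of each of these four legs with the cone on its boundary. Then $b_1(Z)=b^+(Z)=0$. The link of the cone point for leg $i$ is $p_i$-surgery on the unknot, with meridian $\mu_i$. The group $G=\pi_1^{orb}(Z)$ is obtained from $\pi_1(W)$ by killing the meridians of the remaining spheres, that is, by killing $\mu_0$ and the $\mu_i$ with $i\notin\{i_1,\dots,i_4\}$.

In particular $G^{ab}$ has odd order, and we have a homomorphism $\Delta^+\to G$. It kills all but four of the elements of Lemma~\ref{longitude}, and we rename the images of those four $y_1,\dots,y_4$, in order. By Proposition~\ref{pairing}(2), they satisfy the hypotheses of Theorem~\ref{extension}. The longitude of $K$ bounds a parallel copy of the slice disc, so its lift is null-homotopic in $W$. Hence in $G$ we have
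\[
c=y_1y_2y_3y_4=(y_4y_3y_2y_1)^{-1},\qquad c^2=1 .
\]

Since $p,q\geq3$, we can choose $A_1$ and $A_2$ as in Lemma~\ref{matrices} with $A_1^p=A_2^q=1$. Let $\alpha$ be given by Theorem~\ref{extension}, and put $A_3=\alpha(y_3)$. Then $A_3$ is conjugate to $A_1^{-1}$, and $\alpha(c)=1$ gives
\[
A_1A_2A_3=\alpha(y_4)^{-1}=A_3A_2A_1 .
\]
This contradicts Lemma~\ref{matrices}.
\end{proof}

\section{Sliceness of even pretzel knots}

Now let $K$ be even. After a cyclic permutation, the even parameter is $a=p_n$. If $n$ is even there is a second unpaired parameter $b$, which is odd, and after reflecting $K$ we may assume that $a+b=1$. (We no longer need the normalization $\epsilon>0$.)

\begin{proof}[Proof of Theorem~\ref{eventhm}]
If $n$ is odd then no two pairs cross, by Proposition~\ref{evencross} below, and we finish as in the proof of Theorem~\ref{oddthm}.

Suppose that $n$ is even. By Proposition~\ref{evencross}, a pair whose parameters are not $\pm b$ crosses no other pair. Take one that is innermost among these. The parameters between its members are all $\pm b$, and by Proposition~\ref{separate} the two signs occur equally often. So we can delete them by adjacent cancellations, and then delete the pair. The conclusions of both propositions persist for the remaining pairs with parameters other than $\pm b$, so we can repeat. We are left with $a$ and a string of parameters $\pm b$, in which $b$ occurs once more often than $-b$. This reduces to $(b,a)$, so $K$ is simple ribbon.
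\end{proof}

\subsection{The signature function}

A \emph{coloring} is a choice of complex numbers $\zeta_1,\dots,\zeta_n$ with $\zeta_i^{p_i}=1$, such that $\zeta_i\zeta_j=1$ for each pair and $\zeta_k=1$ for unpaired $k$. The \emph{color} of gap $i$ is $z_i=\zeta_1^2\cdots\zeta_i^2$, a root of unity of odd order. Note that $z_0=z_{n-1}=z_n=1$. For $z\in\C$ let
\[
R_z=\begin{bmatrix}\operatorname{Re}z&\operatorname{Im}z\\ \operatorname{Im}z&-\operatorname{Re}z\end{bmatrix},
\]
a matrix with eigenvalues $\pm|z|$. A coloring gives a dihedral representation $\tau_i\mapsto R_{z_i}$ of $\Delta$. For $s=e^{i\phi}$ with $0<\phi<\pi$, we twist it to a representation $\alpha$ of the knot group that sends the oriented meridians of gap $i$ to $sR_{z_i}\in U(2)$. As $\alpha$ is metabelian, it is defined on the $0$-surgery $M$ of $K$.

We define functions $E$ and $O$ of $\phi$, real and complex respectively, by $E=\sum E_i$ and $O=\sum O_i$. For $i<n$,
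\begin{equation}\label{oddterms}
E_i=\frac{\operatorname{Re}\zeta_i-\cos\phi\cos p_i\phi}{\sin p_i\phi},\qquad
O_i=\frac{z_{i-1}\zeta_i\cos\phi-\frac12(z_{i-1}+z_i)\cos p_i\phi}{\sin p_i\phi},
\end{equation}
while
\begin{equation}\label{eventerms}
(E_n,O_n)=\begin{cases}\dfrac{2}{a\sin\phi}\,(1,\cos\phi)&\text{if $n$ is odd,}\\[2ex] -\cot(a\phi/2)\,(\cos\phi,1)&\text{if $n$ is even.}\end{cases}
\end{equation}
The two terms of a pair cancel in $E$, so $E$ does not depend on the coloring. Let $O_*$ be the value of $O$ for the trivial coloring, in which all $\zeta_i=1$. It is real, and pairs cancel in it too.

\begin{prop}\label{obstruction}
For every coloring, $(E^2-|O|^2)(E^2-O_*^2)\geq0$ at all $\phi\in(0,\pi)$ where these functions are finite.
\end{prop}

\begin{proof}
By continuity we may discard finitely many values of $\phi$, and we do so freely. We may also assume that both factors are nonzero. The Hermitian matrix $E+R_O$ has determinant $E^2-|O|^2$, so it suffices to show that its signature is the same for the given coloring as for the trivial one.

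The representation $\alpha$ is induced from a character of the double cover of $M$. This character is the product of $\gamma\mapsto s^{\operatorname{lk}(\gamma,K)}$ with the character of $H_1(Y)$ given by $\mu_0\mapsto1$ and $\mu_i\mapsto\zeta_i^2$. The first factor extends over the disc exterior, and the second extends over $W$ by Proposition~\ref{pairing}(2). So Proposition~\ref{vanishing} gives $\rho(M,\alpha)=0$ whenever $M$ is acyclic.

The even region joins its two left ends to each other, so the two strands of every gap run in opposite directions. It follows that the strands of each odd region are parallel, and that those of the even region are parallel iff $n$ is even. Let $J$ be an unknot encircling the two strands of gap $0$. Then $\alpha(J)=1$, so $\alpha$ is defined on the manifold $M'$ obtained from $M$ by $0$-surgery on $J$.
\smallskip

\noindent{\bf Step 1: $M'$ is acyclic, and $\rho(M',\alpha)$ does not depend on the coloring.}

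In $S^3_0(J)=S^1\times S^2$, each gap gives a sphere that meets $K$ twice. Cutting along these spheres and capping off gives the links $T(2,p_i)$. Hence $K\subset S^1\times S^2$ is the connected sum of the knots $T(2,p_i)$, $i<n$, with a knot $K_0$ whose exterior is that of $T(2,a)$ with two meridional annuli identified. Let $M_i$ be $0$-surgery on $T(2,p_i)$, and let $M_0$ be the surgery on $K_0$ with the induced framing. Since $\alpha$ kills the longitudes of the $T(2,p_i)$, it induces representations $\alpha_i$ of all these manifolds.

On the exterior of $T(2,a)$, every meridian maps to $sR_1$. The stable letter for the identification of annuli maps to a matrix that commutes with $R_1$. A reflection generates its own centralizer in a dihedral group of twice odd order, so $\alpha_0(\gamma)=(sR_1)^{\operatorname{lk}(\gamma,K)}$ for all $\gamma$. This does not depend on the coloring. For all but finitely many $s$, the manifold $M_0$ is acyclic because $T(2,a)$ has nonzero Alexander polynomial, and the other $M_i$ are acyclic because $T(2,p_i)$ is fibered.

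There is a standard cobordism from $\bigsqcup_{i=0}^{n-1} M_i$ to $M'$ (compare \cite{COT04}). One thickens the $M_i$ and, for each $i\geq 1$, glues the surgery solid torus of $M_i$ to a neighborhood of a meridian of $K_0$. The solid tori are acyclic as $s\neq\pm1$, so the cobordism and $M'$ are acyclic by Mayer-Vietoris. By \eqref{aps}, $\rho(M',\alpha)-\sum\rho(M_i,\alpha_i)$ does not depend on the coloring. Finally, for a pair $\{i,j\}$, reflection identifies $M_j$ with $-M_i$. As $\zeta_j=\bar\zeta_i$, it identifies $\alpha_j$ with $\alpha_i$ or its complex conjugate, up to equivalence. So these two terms cancel.
\smallskip

\noindent{\bf Step 2: the surgery cobordism from $M'$ to $M$ has twisted intersection form $\pm(E+R_O)/(2\sin\phi)$.}

Since $M'$ is acyclic, the second homology of this cobordism is $\C^2$, and its form is the twisted linking number of the attaching circle with its framing. The complement of that circle is $M-J$. Its meridian is the longitude of $J$, and its framing is the meridian of $J$. So the form is computed as follows. Given $I\in\C^2$, there is a unique class in $H^1(M-J;\alpha)$ with value $I$ on the longitude of $J$, and the matrix of the form takes $I$ to the value $U$ of this class on the meridian of $J$. All of this holds up to an overall sign, fixed by conventions and independent of the coloring.

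View a cocycle as an affine action on $\C^2$ with linear part $\alpha$. The longitude and meridian of $J$ act as translations by $I$ and $U$, and each meridian of $K$ has a unique fixed point. Consider the sum of the fixed points for the two strands of a gap. Passing under $J$ changes it by $\pm2U$. So $\pm 2U$ is the sum of its changes across the $n$ twist regions, and we need to show that the change across region $i$ is $(E_i+R_{O_i})I/\sin\phi$.

Let $x_0,x_1$ be the affine maps for the upper left and upper right meridians of the region, and $x_0',x_1'$ those for the lower ones, all oriented as if the strands pointed down. Let $P_0,P_1,P_0',P_1'$ be their fixed points, and let $m_j$ be the common linear part of $x_j$ and $x_j'$. The pair $(x_0',x_1')$ is obtained by applying $(x_0,x_1)\mapsto(x_0x_1x_0^{-1},x_0)$ a total of $p_i$ times. The longitude of $J$ is $x_0^{-1}x_0'=x_1(x_1')^{-1}$, so
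\begin{equation}\label{current}
I=(1-m_0^{-1})(P_0-P_0')=(1-m_1)(P_1-P_1').
\end{equation}
Put $u=P_1-P_0$ and $u'=P_1'-P_0'$, so that the change we want is $u+u'$. Write $C(g)=(1+g)(1-g)^{-1}$. Then \eqref{current} gives
\[
u-u'=\tfrac12\big(C(m_0)+C(m_1)\big)I,\qquad\text{and}\qquad C(sR_z)=i\,\frac{\cos\phi+R_z}{\sin\phi}\quad\text{for }|z|=1 .
\]
When the strands are parallel, we may assume that $m_0=sR_{z_{i-1}}$ and $m_1=sR_{z_i}$. Indeed, the other direction replaces $\phi$ by $-\phi$, and the formulas we obtain are even in $\phi$.

Suppose that $p_i=2k+1$, and let $R=R_{z_{i-1}\zeta_i}$. The map $(x_0x_1)^kx_0$ conjugates $x_0$ to $x_1'$ and $x_1$ to $x_0'$, and its linear part is $s^{p_i}R$. So $u'=-s^{p_i}Ru$. Since $R_{z_{i-1}}+R_{z_i}=2(\operatorname{Re}\zeta_i)R$, we get
\[
u+u'=C(-s^{p_i}R)(u-u')=\frac{(R-\cos p_i\phi)\big(\cos\phi+(\operatorname{Re}\zeta_i)R\big)}{\sin p_i\phi\,\sin\phi}\,I .
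\]
Expanding gives \eqref{oddterms}.

In the even region, $(x_0x_1)^{a/2}$ conjugates $x_j$ to $x_j'$. If the strands are parallel, then $u'=s^au$, and so $u+u'=C(s^a)C(sR_1)I$. If they are not, then $m_1=m_0^{-1}$, and $x_0x_1$ is translation by $(m_0-1)u$. In that case $u'=u$, and \eqref{current} gives
\[
I=\tfrac a2(1-m_0^{-1})(1-m_0)u=a(1-\cos\phi\,R_1)u .
\]
These two formulas give \eqref{eventerms}, which completes Step 2.
\smallskip

Since $E+R_O$ is nonsingular, $M$ is acyclic, and so $\rho(M,\alpha)=0$. By \eqref{aps} and the two steps, the signature of $E+R_O$ is the same for both colorings.
\end{proof}

When $n$ is even, we put $B=(\cos\phi-\cos b\phi)/\sin b\phi$. Then
\[
E=\frac{1-\cos\phi\cos b\phi}{\sin b\phi}-\cos\phi\cot\frac{a\phi}2,\qquad O_*=B-\cot\frac{a\phi}{2}.
\]
We have $E+O_*=(1+\cos\phi)(\tan\frac{b\phi}2-\cot\frac{a\phi}2)$ and $E-O_*=(1-\cos\phi)(\cot\frac{b\phi}2+\cot\frac{a\phi}2)$. Since $a+b=1$, it follows that
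\begin{equation}\label{det}
E^2-O_*^2=-\frac{\sin^3\phi}{\sin b\phi\,\sin^2(a\phi/2)} .
\end{equation}

\subsection{Crossing pairs}

\begin{prop}\label{evencross}
Suppose that $K$ is even, and that a pair with parameters $\pm p$ crosses a pair with parameters $\pm q$. Then $n$ is even and $|p|=|q|=b=3$.
\end{prop}

\begin{proof}
Let the four indices be $i_1<i_2<i_3<i_4$, with parameters $p,q,-p,-q$. For any $\xi,\eta$ with $\xi^p=\eta^q=1$, there is a coloring with values $\xi,\eta,\bar\xi,\bar\eta$ at these indices and $1$ elsewhere. The successive colors of the gaps are $1,\xi^2,\xi^2\eta^2,\eta^2,1$. By \eqref{oddterms},
\[
O=\frac{\cos\phi}{\sin p\phi}(\xi-\xi\eta^2)+\frac{\cos\phi}{\sin q\phi}(\xi^2\eta-\eta)+u_1+u_2\xi^2+u_3\xi^2\eta^2+u_4\eta^2,
\]
where the $u_j$ are real functions of $\phi$ alone and $\sum u_j=O_*$. As $|p|,|q|\geq3$, the eight monomials are distinct characters of $\Z_{|p|}\times\Z_{|q|}$. So the average of $|O|^2$ over all $(\xi,\eta)$ is the sum of the squares of their coefficients.

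Let $\Omega\subset(0,\pi)$ be the open set where $E$ and $O_*$ are finite and $O_*^2<E^2$. On $\Omega$, Proposition~\ref{obstruction} gives $|O|^2\leq E^2$ for every coloring. Averaging, we find that at all but finitely many points of $\Omega$,
\begin{equation}\label{average}
E^2\ \geq\ 2\cos^2\phi\left(\frac1{\sin^2p\phi}+\frac1{\sin^2q\phi}\right)+\frac{O_*^2}4\ \geq\ 4\cos^2\phi+\frac{O_*^2}4 .
\end{equation}
By continuity, the outer inequality holds on all of $\Omega$.
\smallskip

\noindent{\bf Case 1: $n$ is odd.}
By \eqref{eventerms}, $\Omega=(0,\pi)$. The middle term of \eqref{average} tends to infinity as $\phi\to\pi/|q|$, while $E$ stays bounded. This is a contradiction.
\smallskip

\noindent{\bf Case 2: $n$ is even and $b\neq3$.}
Take $\phi=\pi/(2|b|)$ if $b\leq-3$, and $\phi=3\pi/(2b)$ if $b\geq5$. Then $\sin b\phi=-1$ and $x:=\sin\phi\leq\sin(3\pi/10)<5/6$. Since $a\phi\equiv\phi+\pi/2 \pmod{2\pi}$, we have $\cot(a\phi/2)=\cos\phi/(1+x)$. Hence $E=x-2$ and $|O_*|\geq\frac32\cos\phi$, and $\phi\in\Omega$ by \eqref{det}. Now \eqref{average} gives $(2-x)^2\geq\frac92(1-x^2)$, that is, $11x^2-8x-1\geq0$. This is false for $0\leq x\leq5/6$.
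\smallskip

\noindent{\bf Case 3: $n$ is even and $b=3$.}
Here $a=-2$, and $\Omega=(\pi/3,2\pi/3)$ by \eqref{det}. If $|q|\geq5$, then the middle term of \eqref{average} has a pole at $\pi(|q|-1)/(2|q|)\in\Omega$, which is impossible. So $|q|=3$, and likewise $|p|=3$.
\end{proof}

\subsection{Pairs that separate the unpaired parameters}

It remains to rule out knots such as $P(q,b,-q,a)$, the family considered in \cite{Mil15}.

\begin{prop}\label{separate}
Suppose that $K$ and $n$ are even, and let $\{i,j\}$ be a pair with $i<j$. Then $b$ and $-b$ occur equally often among $p_{i+1},\dots,p_{j-1}$.
\end{prop}

\begin{proof}
Let $\nu$ be the number of occurrences of $b$ minus the number of occurrences of $-b$. Choose a coloring that is nontrivial only on this pair, with $\zeta_i^2=e^{i\theta}$ and $\cos\theta<0$. Then $O_i+O_j=0$. By Proposition~\ref{evencross}, an index between $i$ and $j$ whose parameter is not $\pm b$ has its partner between $i$ and $j$, so those terms cancel as well. Therefore $O=O_*+(e^{i\theta}-1)\nu B$, and
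\[
|O|^2=O_*^2-2(1-\cos\theta)\,\nu B\,(O_*-\nu B).
\]
Using \eqref{det}, the ratio $(E^2-|O|^2)/(E^2-O_*^2)$ equals
\[
1-2\nu(1-\cos\theta)\,\frac{(\cos\phi-\cos b\phi)\sin^2(a\phi/2)}{\sin^3\phi}\left((1-\nu)B-\cot\frac{a\phi}2\right).
\]
By Proposition~\ref{obstruction}, this function is never negative.

At $\phi_0=\pi/|b|$ we have $\cos b\phi_0=-1$, $\sin^2(a\phi_0/2)=\cos^2(\phi_0/2)$ and $\cot(a\phi_0/2)=-\tan(\phi_0/2)$, and $B$ has a simple pole. If $\nu\neq0,1$, then the ratio has a simple pole at $\phi_0$, and so changes sign. If $\nu=1$, then its limit at $\phi_0$ is
\[
1-\frac{1-\cos\theta}{1-\cos\phi_0},
\]
which is negative because $\cos\theta<0<\cos\phi_0$. Hence $\nu=0$.
\end{proof}

\end{document}
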